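\documentclass[12pt,leqno,twoside]{article}
\usepackage{amsmath,amssymb,amsthm,a4,indentfirst}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\bs}{\bar\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
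\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Periodic solutions near the domain boundary and non-integrability of the vortex dipole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two point vortices of strengths $1$ and $-1$ in a bounded simply connected domain $\Om\subset\C$ with smooth boundary. In a disc this Hamiltonian system is Liouville integrable. We prove that there is no other integrable domain: if the system has a real analytic first integral independent of the energy, even one defined only near the boundary, then $\Om$ is a disc. No convexity, symmetry or closeness to a disc is assumed.

More precisely, in every other domain all but countably many of the low energy surfaces carry infinitely many isolated periodic solutions, along which the vortices travel around the boundary in opposite directions. The proof continues resonant invariant tori to complex energies, along a loop around the threshold at which the two vortices pair off and leave the boundary.
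\end{abstract}

{\bf MSC 2020:} Primary: 37J30; Secondary: 37J46, 37E40, 76B47

{\bf Key words:} point vortices; vortex dipole; non-integrability; periodic solutions; Birkhoff conjecture

\section{Introduction}\label{sec:intro}

Point vortices $z_1,\dots,z_N$ with strengths $\kappa_j\ne0$ in a bounded simply connected domain $\Om\subset\C$ obey the Hamiltonian system
\begin{equation}\label{eq:HS}
\kappa_j\dot z_j=-i\nabla_{z_j}H(z),\qquad
H(z)=\sum_{j\ne l}\kappa_j\kappa_lG(z_j,z_l)-\sum_j\kappa_j^2h(z_j);\tag{HS}
\end{equation}
see \cite{lin}. Here $G(z,w)=-\frac1{2\pi}\log|z-w|-g(z,w)$ is the Dirichlet Green function and $h(z)=g(z,z)$ is the Robin function. The Hamiltonian is real analytic on the space $\cF_N(\Om)$ of $N$-tuples of distinct points.

One vortex is integrable in every domain. Two vortices are integrable in a disc, where the angular momentum is conserved. Beyond such cases \eqref{eq:HS} is generally regarded as non-integrable \cite{bdg,fw}, but proofs are scarce. For four vortices in the plane see \cite{kc}, and for the restricted two-vortex problem in closed domains see \cite{zf}. As reported in \cite{fw}, F\'ejoz has proved non-integrability for two vortices of equal or nearly equal strengths in generic deformations of the disc. This leaves open which domains are integrable.

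More is known about special solutions in general domains. Periodic solutions made of tight clusters were constructed in \cite{bd,bg,bs,geb}. Bartsch, Dai and Gebhard \cite{bdg} found choreographies of identical vortices running along the boundary, and showed how the curvature affects their motion. F\'ejoz and Wang \cite{fw} obtained periodic orbits and invariant tori for two vortices in several asymptotic regimes. They point out that a further regime, in which both vortices follow the same boundary curve and meet repeatedly, is not perturbative.

This paper uses that regime to determine the integrable domains for a \emph{dipole}, that is, for $N=2$ and $\kappa_1=-\kappa_2$. The dipole is of particular interest because at low energy it resembles a billiard ball. It crosses the domain on a straight line, splits at the wall, and forms again where its two halves meet \cite{dgk,fw}. Our question is therefore the vortex counterpart of Birkhoff's conjecture on integrable billiards. For billiards we refer to \cite{adk,ks,bm} and to the recent preprint \cite{oa} on tables with a collar of caustics; these results are not used here. We prove that the disc is the only smooth simply connected domain in which the dipole is integrable. To our knowledge its non-integrability had not been proved in any such domain, not even in an ellipse.

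The proof starts from Poincar\'e's observation that an analytic integral forces resonant tori to survive \cite{poi}. As for billiards \cite{adk,ks}, each surviving torus yields a Fourier condition. Here this condition equates a Fourier coefficient of the curvature with one of a nonlocal kernel determined by the Riemann map. It implies that the boundary is analytic. The main difficulty is to separate the local from the nonlocal term. To do so we continue the torus along a loop of complex energies, after which the local term has changed sign. Hence both terms vanish. The next order of the expansion and an argument from function theory then identify the disc. The general idea that complex branching obstructs integrability is familiar from Ziglin's work \cite{zig}.

Section~\ref{sec:results} contains the statements. In Section~\ref{sec:prelim} we reduce the dynamics to a twist map and relate first integrals to its resonant tori. Section~\ref{sec:proof} proves the main theorem, up to a characterization of the disc which is established in Section~\ref{sec:disc}.

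\section{Statement of results}\label{sec:results}

Let $\Om\subset\C$ be a bounded simply connected domain whose boundary $\Ga$ is of class $C^\infty$. After rescaling time, a dipole has strengths $\kappa_1=1$, $\kappa_2=-1$, so that
\[
H(z_1,z_2)=-2G(z_1,z_2)-h(z_1)-h(z_2).
\]
We write $\Sigma_E=H^{-1}(E)$. A nonconstant periodic orbit is called \emph{isolated} if it corresponds to an isolated fixed point of the second iterate of its Poincar\'e map in $\Sigma_E$.

\begin{Thm}\label{thm:main}
Suppose that $\Om$ is not a disc. There are $E_0\in\R$, $C>0$ and a countable set $\mathcal E\subset\R$ such that every $E<E_0$ outside $\mathcal E$ is a regular value of $H$, and $\Sigma_E$ contains a compact invariant set $\Lambda_E$ with the following properties.

\noindent (1) On $\Lambda_E$ both vortices have distance at most $Ce^{3\pi E/4}$ from $\Ga$.

\noindent (2) $\Lambda_E$ contains infinitely many isolated periodic orbits. Along each of them the two vortices wind around $\Ga$ in opposite directions.

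\noindent (3) Every real analytic first integral defined on an open neighbourhood $U$ of $\Lambda_E$ in $\Sigma_E$ is constant on a component of $U$.
\end{Thm}

\begin{Cor}\label{cor:main}
The following are equivalent.

\noindent (i) $\Om$ is a disc.

\noindent (ii) The dipole has a real analytic first integral $F:\cF_2(\Om)\to\R$ with $dF\wedge dH\not\equiv0$.

\noindent (iii) For some small $\eps>0$ it has such an integral on the set of all $z\in\cF_2(\Om)$ with $\dist(z_1,\Ga)<\eps$ and $\dist(z_2,\Ga)<\eps$.
\end{Cor}

\begin{Rem}\rm
a) Nothing is assumed about the critical points of $F$, about its complex extension, or about its behaviour at the boundary of phase space.

b) Ellipses other than discs are not integrable, in contrast to billiards.

c) The obstruction in Theorem~\ref{thm:main} is the break-up of infinitely many resonant tori. We do not claim that the topological entropy is positive. Other ratios of the strengths and multiply connected domains are not treated.
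\end{Rem}

\begin{Ex}\label{ex:disc}\rm
In the unit disc
\[
e^{2\pi H}=\frac{(1-|z_1|^2)(1-|z_2|^2)|z_1-z_2|^2}{|1-z_1\bar z_2|^2},
\]
and $F=|z_1|^2-|z_2|^2$ is an independent first integral. A periodic orbit that is not a rigid rotation can be rotated into a family of periodic orbits, so it is not isolated.
\end{Ex}

From now on we scale $\Om$ so that $\Ga$ has length $2\pi$. Let $\ga:\T=\R/2\pi\Z\to\Ga$ be a positively oriented parametrization by arc length, and define the curvature $k$ by $\ga''=ik\ga'$. Let $\phi$ map $\Om$ conformally onto the unit disc. It extends to a smooth diffeomorphism of the closures \cite[Section~3.3]{pom}. Its Schwarzian derivative is denoted by $S_\phi$. The dynamics will lead us to the hypothesis of the following proposition.

\begin{Prop}\label{prop:disc}
If $k(s)$ and $S_\phi(\ga(s))\ga'(s)^2$ are trigonometric polynomials in $s$, then $\Om$ is a disc.
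\end{Prop}

\section{Preliminaries}\label{sec:prelim}

\subsection{The boundary layer}

Put
\[
\rho=\frac{1-|\phi|^2}{|\phi'|},\qquad
Q(z_1,z_2)=\frac{|\phi(z_1)-\phi(z_2)|^2}{|\phi'(z_1)\phi'(z_2)|}.
\]
Then $2\pi h=-\log\rho$ and $4\pi G=\log(1+\rho(z_1)\rho(z_2)/Q)$, hence
\begin{equation}\label{eq:H}
e^{-2\pi H}=\frac1{\rho(z_1)\rho(z_2)}+\frac1{Q(z_1,z_2)}.
\end{equation}
In particular the energy surfaces are compact.

Near $\Ga$ write $z=\ga(s)+id\,\ga'(s)$ and $a=d-\frac12k(s)d^2$. In the coordinates $(s,a)$ the area form is $ds\wedge da$. For two points $(s_j,a_j)$ we set
\[
m=\frac{s_1+s_2}2,\quad x=s_1-s_2\in[-\pi,\pi],\quad a_\pm=a_1\pm a_2,\quad \ell=2\sin\frac x2 .
\]
We also define $\theta$ by $\phi(\ga(s))=e^{i\theta(s)}$, and
\begin{gather*}
r(s)=\re\big(S_\phi(\ga(s))\ga'(s)^2\big),\qquad R=\frac{\rho(z_1)\rho(z_2)}{4a_1a_2},\\
\Psi(s_1,s_2)=\log\left|\frac{e^{i\theta(s_1)}-e^{i\theta(s_2)}}{e^{is_1}-e^{is_2}}\right|,\qquad W=\pa_{s_1}\pa_{s_2}\Psi .
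\end{gather*}
The functions $\Psi$ and $W$ are smooth on $\T^2$. We extend $R$ and $Q$ smoothly to small negative $a_j$. If $\Ga$ is analytic we take the analytic extensions.

\begin{Lem}\label{lem:exp}
(a) $S_\phi(\ga)\ga'^2=r-ik'$, and $\rho=2a\big(1+\frac13r(s)a^2+O(a^3)\big)$.

\noindent (b) Up to terms of order five in $(x,a_1,a_2)$,
\[
Q=x^2+a_-^2+k(m)a_+(a_-^2-x^2)-\tfrac16r(m)(x^4-a_-^4)+Q_4,
\]
where $Q_4$ is a quartic form whose coefficients are linear combinations of $k(m)^2$ and $k'(m)$. Moreover, $Q-\ell^2-a_-^2$ is a linear combination with smooth coefficients of $x^4$, $a_jx^2$, $a_jxa_-$ and $a_ja_-^2$, $j=1,2$.

\noindent (c) For $a_1=a_2=0$ and $x\ne0$ one has $Q^{-1}=\ell^{-2}+W$ and $\pa_{a_j}Q^{-1}=k(s_j)Q^{-1}$.
\end{Lem}

\begin{proof}
We may replace $\phi$ by a conformal map $\psi$ onto the upper half-plane. This does not change $Q$ or $S_\phi$, and $\rho=2\im\psi/|\psi'|$.

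(a) The real function $\psi\circ\ga$ has Schwarzian derivative $S_\phi\ga'^2+ik'+k^2/2$, which gives the first claim. Fix $s$ and put $w=(z-\ga)/\ga'$ and $M=w/(1+ikw/2)$. The M\"obius map $M$ sends the osculating circle to $\R$. We can therefore choose $\psi=M+\frac16S_\phi\ga'^2M^3+O(M^4)$. On the normal $w=id$ the value of $M$ is imaginary and $2\im M/|M'|=2a$. This gives the expansion of $\rho$, whose first terms are well known \cite{bf}.

(b) The Euclidean metric is $(1-2ka)ds^2+(1+2ka)da^2+O(a^2)$, and $|z_1-z_2|^2$ is even in $(x,a_-)$. This determines the quadratic and cubic terms of $|z_1-z_2|^2$. Its quartic terms are universal polynomials in the derivatives of $k$, so by scaling they are linear in $k^2$ and $k'$. Now use
\[
Q=|z_1-z_2|^2\Big(1-\tfrac16\re\big(S_\phi(z_1)(z_1-z_2)^2\big)+O(|z_1-z_2|^3)\Big)
\]
and $z_1-z_2=\ga'(m)(x+ia_-)$ up to second order terms. For the last claim, observe that $Q-\ell^2-a_-^2$ vanishes to second order on $\{x=a_-=0\}$, has no quadratic terms, and is $O(x^4)$ for $a_1=a_2=0$.

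(c) On the boundary $Q^{-1}=\pa_{s_1}\pa_{s_2}\log|e^{i\theta(s_1)}-e^{i\theta(s_2)}|$. Since $\psi'(\ga)\ga'$ is real, we have $\pa_a\log|\psi'|=k$ on $\Ga$, whereas $\pa_{a_j}|\psi(z_1)-\psi(z_2)|^2=0$ on $\Ga\times\Ga$.
\end{proof}

\subsection{The return map}

Set $\de=e^{\pi E}$, $a_+=\de\si$ and $a_-=\de\eta$. By \eqref{eq:H} the energy surface is given by
\begin{equation}\label{eq:energy}
(\si^2-\eta^2)R=1+\frac{\de^2}{Q-\de^2}.
\end{equation}
The symplectic form has the primitive $a_1ds_1-a_2ds_2=\de(\eta\,dm+\frac12\si\,dx)$. Hence, where \eqref{eq:energy} defines a regular graph $\si=\si(m,\eta,x)$, the orbits are the solutions of
\begin{equation}\label{eq:red}
\frac{dm}{dx}=-\frac12\pa_\eta\si,\qquad \frac{d\eta}{dx}=\frac12\pa_m\si .
\end{equation}
We compare \eqref{eq:energy} with the model $R=1$, $Q=\ell^2+a_-^2$. Its solution is
\[
\si_0=\sqrt{\bs^2+\nu},\qquad\text{where}\quad \eta=\sqrt{1+b^2},\quad \bs=\sqrt{2+b^2},\quad \nu=\frac{\de^2}{\ell^2+\de^2b^2}.
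\]
For $b>0$ the vortices pass each other at $x=0$. At $b=0$ the function $\si_0$ becomes singular there: the vortices pair off and leave the wall. This threshold is the silver ratio threshold of \cite{dgk}.

Fix small constants $c_0$ and $b_0$. We call $(b,\de)$ \emph{admissible} if
\[
0<|b|\le b_0,\qquad 0<|\de|\le2|b|^4 .
\]
In the \emph{real case} $b$ and $\de$ are positive and all variables are real. If $\Ga$ is analytic we also consider the \emph{complex case}. Then $b$ and $\de$ are complex numbers with prescribed arguments in $[-5\pi,5\pi]$, and $|\im m|\le c_0$.

We integrate \eqref{eq:red} along a path $\cC$ from $-\pi$ to $\pi$ which is symmetric under $x\mapsto-x$. Write $\xi=x/\de$. The second half of $\cC$ starts at $0$ and consists of five pieces:
\begin{itemize}
\item $\xi$ follows the ray of argument $\arg b$ up to $|\xi|=\frac1{10}$;
\item $\xi$ follows the circle $|\xi|=\frac1{10}$ from the argument $\arg b$ to the argument $0$;
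\item $\xi$ runs through $[\frac1{10},10]$;
\item $x$ follows the circle $|x|=10|\de|$ from the argument $\arg\de$ to the argument $0$;
\item $x$ runs through $[10|\de|,\pi]$.
\end{itemize}
In the real case $\cC=[-\pi,\pi]$. On the first two pieces $|\nu|\ge40$, on the third $\re\nu>0$, and on the last two $|\nu|\le\frac1{40}$. Consequently, on $\cC$,
\begin{equation}\label{eq:path}
|\ell^2+\de^2b^2|\asymp|x|^2+|\de b|^2,\qquad |\si_0|^2\asymp1+|\nu|,
\end{equation}
and for each fixed $j>\frac12$,
\begin{equation}\label{eq:nu}
\int_\cC|\nu|^j|dx|\le C|\de||b|^{1-2j}.
\end{equation}
These bounds persist if $\eta$ is moved by at most $c_0|b|^2$ while $\cC$ is kept fixed. The branch of $\si_0$ is the even one which is close to $\sqrt2$ at $x=\pm\pi$. In this subsection constants depend only on $\Om$.

\begin{Lem}\label{lem:P}
For admissible $(b,\de)$, equation \eqref{eq:energy} has along $\cC$ a unique solution $\si=\si_0+P$ with $|P|\le\frac12|\si_0|$. It is a regular solution, $P=O(|b\si_0|)$, and
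\[
\int_\cC\sup|\pa_m^i\pa_\eta^jP|\,|dx|\le C|\de|^2|b|^{-3-2j}\qquad(i+j\le2).
\]
The supremum is taken over $m$ and over the neighbourhood of $\eta$ just described.
\end{Lem}

\begin{proof}
With $\lambda=(Q-\ell^2-a_-^2)/(\ell^2+\de^2b^2)$ the equation reads
\begin{equation}\label{eq:fix}
\si^2-\si_0^2=(R^{-1}-1)\Big(1+\frac\nu{1+\lambda}\Big)-\frac{\nu\lambda}{1+\lambda}.
\end{equation}
Let $|\si/\si_0-1|\le\frac12$. Then $a_j=O(|\de\si_0|)$, and Lemma~\ref{lem:exp} and \eqref{eq:path} give
\[
R^{-1}-1=O(|\de\si_0|^2),\qquad \lambda=O(|x|^2+|\de\si_0^3|),\qquad \de\si_0^3=O(|b|).
\]
Thus $1+\lambda$ is bounded away from zero for small $|x|$. For the remaining $x$ this holds because $Q>0$ off the diagonal. Since $\nu x^2=O(|\de|^2)$, the right-hand side of \eqref{eq:fix} is
\[
O\big(|\de^2\si_0^4|+|\de\nu\si_0^3|\big)=O(|b\si_0^2|).
\]
The same bound holds after applying $\si\pa_\si$, $\pa_m$ or $b^2\pa_\eta$ any fixed number of times. The contraction principle, applied to $\si/\si_0$, yields the solution together with
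\[
|\pa_m^i\pa_\eta^jP|\le C|b|^{-2j}\big(|\de^2\si_0^3|+|\de\nu\si_0^2|\big).
\]
Integrate and use \eqref{eq:nu}.
\end{proof}

In the real case \eqref{eq:fix} gives $\si^2>\eta^2$ and $Q>\de^2$, so this graph is indeed part of $\Sigma_E$. The solutions of the model are $\eta=\text{const}$ and $m=m(0)+\mu(x)$, where
\[
\mu(x)=-\frac12\int_0^x\pa_\eta\si_0\,dx=-\frac\eta2\int_0^x\frac{1-\nu^2}{\si_0}\,dx .
\]
Along $\cC$ their coordinate $s_1=m+x/2$ increases by $\om=\om(\eta,\de)=\pi+2\mu(\pi)$.

We use $s=s_1$ and $\eta$ as coordinates on the section $\{s_1-s_2\equiv\pi \bmod 2\pi\}$. Let $\Phi(s,\eta)=(s^+,\eta^+)$ be the lifted return map obtained by integrating \eqref{eq:red} along $\cC$. Put
\[
\vartheta=\frac12-\frac1{2\sqrt2},\qquad c_1=\frac\pi{4\sqrt2}<0.6 .
\]

\begin{Lem}\label{lem:map}
For admissible $(b,\de)$ and $|\im s|\le c_0/2$ the map $\Phi$ is defined, and
\begin{equation}\label{eq:map}
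\begin{gathered}
s^+=s+\om+O(|\de|^2|b|^{-5}),\qquad \eta^+=\eta+O(|\de|^2|b|^{-3}),\\
\pa_\eta s^+=\pa_\eta\om+O(|b|).
\end{gathered}
\end{equation}
In the complex case it is holomorphic in $(s,\eta,\de)$. Furthermore,
\begin{equation}\label{eq:om}
\begin{aligned}
\om&=2\pi\vartheta-c_1b^2+\de b^{-2}+O\big(|b|^4\log\tfrac1{|b|}\big),\\
\pa_\eta\om&=-2(c_1+\de b^{-4})+O\big(|b|^2\log\tfrac1{|b|}\big).
\end{aligned}
\end{equation}
\end{Lem}

\begin{proof}
From $\pa_\eta^j\si_0=O(|\si_0|^{2j+1})$ and \eqref{eq:nu} we get $\pa_\eta\mu=O(1)$, $\pa_\eta^2\mu=O(|b|^{-2})$ and $\im\mu=O(|b|^2)$. The symplectic substitution $m=\tilde m+\mu(x)$ turns \eqref{eq:red} into the system with Hamiltonian $-\frac12P(\tilde m+\mu,\eta,x)$. Divide $\eta$ by the initial value of $b^2$. By Lemma~\ref{lem:P}, the $C^1$ norm of the resulting vector field has integral $O(|\de|^2|b|^{-5})=O(|b|^3)$ along $\cC$. Gronwall's inequality gives \eqref{eq:map}. All estimates survive small deformations of $\cC$, and by Cauchy's theorem such deformations do not change $\Phi$. So $\cC$ may be kept fixed locally in the parameters, and $\Phi$ is holomorphic.

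The function $(1-\nu^2)/\si_0-1/\bs$ equals $-\nu^{3/2}+O(|\nu|^{1/2})$ for $|\xi|\le\frac1{10}$, and it is $O(|\nu|)$ elsewhere. Using the primitive $\xi b^{-2}(\xi^2+b^2)^{-1/2}$ of $(\xi^2+b^2)^{-3/2}$ we obtain
\begin{equation}\label{eq:I1}
\int_\cC\Big(\frac{1-\nu^2}{\si_0}-\frac1\bs\Big)dx=\de\Big(-\frac2{b^2}+O\big(\log\tfrac1{|b|}\big)\Big).
\end{equation}
Since $\pi(1-\eta/\bs)=2\pi\vartheta-c_1b^2+O(|b|^4)$, the formula for $\om$ follows. The model is holomorphic in $\eta$, so Cauchy's estimate gives the formula for $\pa_\eta\om$.
\end{proof}

\subsection{Resonant tori}

Here we are in the real case. Choose $\Delta_0$ and $\de_0$ small and let $I=[\vartheta-\Delta_0,\vartheta)$. For a reduced fraction $p/q\in I$ and $0<\de<\de_0$, \eqref{eq:om} shows that the equation $\om=2\pi p/q$ has a unique admissible solution $\eta_*=\sqrt{1+b_*^2}$. It satisfies $\de^{1/4}\le b_*\le b_0/2$. A point is called \emph{$(p,q)$-periodic} if $\Phi^q(s,\eta)=(s+2\pi p,\eta)$. Over one period of its orbit, $s_1$ increases by $2\pi p$ and $s_2$ decreases by $2\pi(q-p)$.

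The proof of Lemma~\ref{lem:map} represents $\Phi$ as a Hamiltonian flow composed on both sides with the shear $s\mapsto s+\om/2$. Multiply the Hamiltonian by a cut-off function of $(\eta-\eta_*)/b_*^2$, and extend $\om$ to all $\eta\in\R$ with $-C\le\pa_\eta\om\le-1/C$. The result is an exact symplectic twist map of the whole cylinder which depends continuously on $\de$. It satisfies \eqref{eq:map} with $b=b_*$, and it agrees with $\Phi$ on an annulus $|\eta-\eta_*|\le cb_*^2$. We write $(s^{(j)},\eta^{(j)})$ for its orbits.

Let $\cM=\cM(p/q,\de)$ be the union of its action minimizing $(p,q)$-periodic orbits, the momentum being $-\eta$. We need the following standard facts \cite{ban,mf,mms}.
\begin{itemize}
\item[(M1)] $\cM$ is nonempty, compact, and projects injectively to the $s$-circle. Its orbits satisfy $|s^{(j)}-s^{(0)}-2\pi jp/q|<2\pi$.
\item[(M2)] $\cM$ is also the union of the minimizing $(2p,2q)$-periodic orbits.
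\item[(M3)] There are no conjugate points: $\pa_\eta s^{(j)}\ne0$ on $\cM$ for all $j\ge1$.
\end{itemize}
Apply (M1) and \eqref{eq:map} to $j\asymp b_*^{-5/2}$ iterates. On $\cM$ this gives $|\om-2\pi p/q|\le2\pi/j+Cjb_*^5+Cb_*^3$, hence
\begin{equation}\label{eq:loc}
|\eta-\eta_*|\le Cb_*^{5/2}\qquad\text{on }\cM .
\end{equation}
Thus $\cM$ consists of true orbits of the dipole. We call it \emph{complete} if it projects onto the circle, in which case it is the trace of an invariant torus of periodic orbits. The fraction $p/q$ is \emph{persistent} if $\cM(p/q,\de)$ is complete for all $\de\in(0,\de_0)$.

Part (b) of the next lemma is a version of a dichotomy from \cite{ams,fs}. We include a proof because our coordinates need not be analytic, although the flow is.

\begin{Lem}\label{lem:dich}
(a) If $\cM$ is not complete, it contains an isolated periodic orbit.

\noindent (b) If $p/q$ is not persistent, then $\cM(p/q,\de)$ is complete for at most countably many $\de$.
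\end{Lem}

\begin{proof}
(a) Choose a point of $\cM$ above a boundary point of its projection. Near this point move the section along the flow to an analytic transversal. By (M3) the derivative of $\Phi^{2q}$ is not the identity. The nearby $(2p,2q)$-periodic points are therefore the zeros of an analytic function on an analytic arc. Either our point is isolated among them, or they fill the arc. In the second case the action is constant on the arc, so the arc lies in $\cM$ by (M2). By (M1) it projects onto an open interval, contrary to the choice of the point.

(b) Let $Z$ be the set of all $\de\in(0,\de_0)$ for which $\cM$ is complete. It is relatively closed, because limits of minimizers are minimizers. Suppose that $\de_i\to\de_*\in(0,\de_0)$ with $\de_i\in Z\setminus\{\de_*\}$. By (M3) the equation $s^{(q)}=s+2\pi p$ defines, near $\cM(p/q,\de_*)$, a smooth surface $\mathcal Y$ in $(s,\eta,\de)$-space which is a graph over $(s,\de)$. For $\de$ near $\de_*$ it contains $\cM(p/q,\de)$.

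Near any point of $\cM(p/q,\de_*)$ pass to an analytic transversal in $\cF_2(\Om)$. As in (a), the $(p,q)$-periodic points form the zero set of an analytic function on an analytic surface transverse to the energy levels. This function vanishes on the levels $\de_i$, hence identically. So all points of $\mathcal Y$ with $\de$ near $\de_*$ are $(p,q)$-periodic. Each slice of $\mathcal Y$ has constant action and meets $\cM$, hence equals $\cM$. Thus $\de_*$ is an interior point of $Z$. The accumulation points of $Z$ therefore form an open and closed subset of $(0,\de_0)$, and $Z$ is either everything or discrete.
\end{proof}

The following form of Poincar\'e's argument allows the integral to have arbitrary critical points.

\begin{Lem}\label{lem:poi}
Let $E$ be a regular value of $H$, and let $\Lambda\subset\Sigma_E$ be a compact set containing infinitely many isolated periodic orbits. Then every analytic first integral $F$ on a neighbourhood of $\Lambda$ in $\Sigma_E$ is constant on a nonempty open set.
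\end{Lem}

\begin{proof}
Choose one point on each of these orbits, an accumulation point $z_0$, and an analytic transversal through $z_0$ in $\Sigma_E$. Suppose that $F$ is not constant near $z_0$. The critical points of $F$ on the transversal near $z_0$ lie on the level $F(z_0)$. The reduced complex curve defined by $F-F(z_0)$ is smooth in a punctured neighbourhood of $z_0$. Hence, near every $z\ne z_0$ on the transversal close to $z_0$, we can write $F-F(z)=\pm\psi^j$ with $j\ge1$, $\psi$ real analytic and $d\psi\ne0$.

Take such a $z$ on one of the orbits. Its Poincar\'e map preserves the area form, and it preserves $\psi$ up to sign. So it maps the curve $\psi=0$ to itself and preserves, up to sign, the length element given by the area form divided by $d\psi$. Its second iterate is then the identity on this curve. This contradicts the isolation of the orbit.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

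The heart of the matter is the following rigidity statement.

\begin{Prop}\label{prop:rigid}
If all but finitely many fractions in $I$ are persistent, then $\Om$ is a disc.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:rigid} infinitely many fractions in $I$ are not persistent. Let $\mathcal E$ consist of the countably many critical values of the analytic function $H$, together with all energies at which $\cM$ is complete for some non-persistent fraction. By Lemma~\ref{lem:dich}(b) this set is countable. Let $\de=e^{\pi E}<\de_0$ and $E\notin\mathcal E$. Lemma~\ref{lem:dich}(a) provides an isolated periodic orbit for each non-persistent fraction. Let $\Lambda_E$ be the closure of their union. On these orbits $a_j\le C\de/b_*\le C\de^{3/4}$. This proves (1) and (2), and (3) follows from Lemma~\ref{lem:poi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
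Example~\ref{ex:disc} shows that (i) implies (ii), and (ii) implies (iii) by analyticity. Assume (iii), and suppose that $\Om$ is not a disc. By Theorem~\ref{thm:main}, $dF\wedge dH$ vanishes on a nonempty open part of $\Sigma_E$ for uncountably many $E$. But the zero set of a nontrivial analytic function on a connected open subset of $\R^4$ is covered by countably many hypersurfaces, so it has $\si$-finite three-dimensional measure. This is a contradiction.
\end{proof}

For the rest of this section we assume the hypothesis of Proposition~\ref{prop:rigid}. Since $\vartheta$ is irrational, all fractions in $I$ sufficiently close to $\vartheta$ are persistent.

\subsection{The resonance condition}

Fix $p/q\in I$ and a positive multiple $n$ of $q$, and put $n_2=np/q$ and $n_1=n-n_2$. We let $\de\to0$, and constants may now depend on $n$. In this limit $\om\to\pi(1-\eta/\bs)$, which equals $2\pi p/q$ when
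\begin{equation}\label{eq:b}
b^2=\frac{n_1^2-6n_1n_2+n_2^2}{4n_1n_2},\qquad \bs^2=\frac{n^2}{4n_1n_2}.
\end{equation}
We consider two versions of the limit:
\begin{itemize}
\item[$(+)$] $\arg\de=0$ and $\arg b=0$;
\item[$(-)$] $\Ga$ is analytic, $\arg\de=4\pi$ and $\arg b=\pi$.
\end{itemize}
In both, $\de$ is a positive number. The equation $\om=2\pi p/q$ has a solution $\eta_*(\de)$ whose parameter $b_*$ tends to this $b$. We may take the part $|x|\le10\de$ of $\cC$ to be a fixed path in the $\xi$-plane. We prolong it along the real axis to $\pm\infty$, and all integrals with respect to $\xi$ refer to the resulting path. In functions of $\xi$, the symbol $\nu$ stands for its limit $1/(\xi^2+b^2)$.

We say that $(T_\pm)$ holds if, in the limit $(\pm)$, for every small $\de$ and every real $s$ there is a $(p,q)$-periodic point $(s,\eta)$ with $\eta=\eta_*(\de)+O(\de^2)$ uniformly in $s$. For a persistent fraction $(T_+)$ holds. Indeed, \eqref{eq:map} gives $\om(\eta)-\om(\eta_*)=O(\de^2)$ on $\cM$.

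\begin{Lem}\label{lem:Y}
In both limits,
\[
P=\de\,k(m)K(x/\de)+\de^2Y,\qquad K(\xi)=\frac{\xi^2-\eta^2}{2(\xi^2+b^2)^2}.
\]
Here $Y$ is smooth up to $\de=0$ as a function of $(m,\eta,\xi,\de)$ for $|\xi|\le10$, and as a function of $(m,\eta,x,t)$, $t=\de/x$, for $|\xi|\ge10$.

For fixed $x\ne0$ one has $Y=Y^0+\de Y^1+O(\de^2)$, where, with $y_{1,2}=(\bs\pm\eta)/2$,
\begin{align*}
2\bs Y^0&=W+\dots,\\
2\bs Y^1&=\big(y_1k(s_1)+y_2k(s_2)\big)(W+\ell^{-2})-\bs k(m)x^{-2}+\dots
\end{align*}
The dots denote sums of a function of $s_1$ and a function of $s_2$.

For fixed $\xi$ the limit of $Y$ is
\[
Y^{\rm in}=-\frac{\eta^2(1+\nu)^2}{6\si_0}\,r(m)
\]
plus a combination of $1$, $k(m)^2$ and $k'(m)$ with coefficients independent of $m$.
\end{Lem}

\begin{proof}
In each of the two charts \eqref{eq:energy} is a smooth equation, because $Q/\de^2$ and $Q/x^2$, respectively, are smooth. The implicit function theorem shows that $P$ is smooth. In the first chart $P=0$ for $\de=0$. By Lemma~\ref{lem:exp}(b), the term of order $\de$ satisfies $2\si_0P=-\nu^2\de k\si_0(\eta^2-\xi^2)$, which gives $K$. In the second chart $P-\de kK$ vanishes to second order both on $x=0$ and on $t=0$. So it is divisible by $x^2t^2=\de^2$.

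For fixed $x\ne0$ we have $\si^2=\eta^2+R^{-1}+\de^2Q^{-1}+O(\de^4)$ and $a_j=\de y_j+O(\de^3)$. Lemma~\ref{lem:exp}(a),(c) now gives $Y^0$ and $Y^1$.

For fixed $\xi$, Lemma~\ref{lem:exp}(a),(b) shows that $r$ enters $2\si_0Y^{\rm in}$ with the coefficient
\[
\tfrac16\big(-(\si_0^2+\eta^2)(1+\nu)+\nu^2(\xi^4-\eta^4)\big).
\]
This equals $-\frac13\eta^2(1+\nu)^2$, because $\nu(\xi^2+\eta^2)=1+\nu$ and $\si_0^2=\eta^2+1+\nu$. All other terms of order $\de^2$ are constant in $m$ or multiples of $k^2$ or $k'$.
\end{proof}

Hats denote Fourier coefficients. For $P$ and $Y$ they are taken with respect to $m$, and for $W$ and $\Psi$ with respect to $(s_1,s_2)$. Put $\chi(x)=e^{i(n_2-n/2)x}$. If $f$ is a smooth function on $\T^2$, written in the variables $(m,x)$, then
\begin{equation}\label{eq:pick}
\int_{-\pi}^\pi\wh f_n(x)\chi(x)\,dx=2\pi\wh f_{n_1,n_2}.
\end{equation}
As $0<n_2<n$, this vanishes for functions of $s_1$ alone or of $s_2$ alone.

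\begin{Lem}\label{lem:first}
If $(T_\pm)$ holds, then at $\eta=\eta_*(\de)$
\begin{equation}\label{eq:mel}
\int_\cC\wh P_n(x)e^{in\mu(x)}dx=O(\de^4),
\end{equation}
and
\begin{equation}\label{eq:first}
\wh W_{n_1,n_2}=\pm\frac{n\,n_1n_2}{(n_1^2-6n_1n_2+n_2^2)^{3/2}}\;\wh k_n .
\end{equation}
\end{Lem}

\begin{proof}
Over one period, the periodic orbits stay within $O(\de^2)$ of the model orbits with $\eta=\eta_*$. The total change of $\eta$ along them is zero. By \eqref{eq:red} and Lemma~\ref{lem:P}, for all real $s$,
\[
\sum_{j=0}^{q-1}\int_\cC\pa_mP\big(s+2\pi jp/q+\mu(x),\eta_*,x\big)dx=O(\de^4).
\]
The $n$-th Fourier coefficient in $s$ is \eqref{eq:mel}.

Now $e^{in\mu}\to\chi$ boundedly, and $Y$ is bounded. Divide \eqref{eq:mel} by $\de^2$ and use dominated convergence and \eqref{eq:pick}. This gives
\[
\wh k_n\int K\,d\xi+\frac\pi\bs\wh W_{n_1,n_2}=0 .
\]
For $b>0$ the integral over $\R$ is $-\pi/(4b^3)$. In the limit $(-)$ the full turns around $|\xi|=10$ contribute nothing, since $K$ is even. The rest of the path avoids the poles $\pm ib$ while $\arg b$ grows from $0$ to $\pi$. By analytic continuation the integral is again $-\pi/(4b^3)$, now with $b<0$. Inserting \eqref{eq:b} gives \eqref{eq:first}.
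\end{proof}

\subsection{Analyticity of the boundary}

So far only the limit $(+)$ is available. We combine it with the parameter trick of Angenent \cite{ang}.

\begin{Lem}\label{lem:analytic}
$\Ga$ is real analytic.
\end{Lem}

\begin{proof}
Write $\ga'=e^{i\alpha}$, so that $\alpha'=k$. For large $n$ let $n_2=\lfloor\vartheta n\rfloor$. Then $n_2/n$ is persistent, and
\[
n_1^2-6n_1n_2+n_2^2=8(n_2-\vartheta n)(n_2-(1-\vartheta)n)=O(n).
\]
Since $\wh W_{n_1,n_2}=-n_1n_2\wh\Psi_{n_1,n_2}$, equation \eqref{eq:first} becomes
\begin{equation}\label{eq:gain}
\wh{(\alpha-s)}_n=\beta_n\wh\Psi_{n_1,n_2}\quad\text{for }n\ge n_0,\qquad \beta_n=O(n^{-1/2}).
\end{equation}

We regard both sides as functions of $v=\theta-s\in H^3(\T)$. The divided difference $f\mapsto(f(s_1)-f(s_2))/(e^{is_1}-e^{is_2})$ maps $H^3(\T)$ boundedly into the Banach algebra $H^{5/2}(\T^2)$. Indeed, it sends $e^{ins}$ to a sum of $|n|$ modes whose frequencies have size $O(|n|)$ and total degree $n-1$. Hence $v\mapsto\Psi\in H^{5/2}(\T^2)$ is real analytic near the function $v_0$ belonging to $\Om$.

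The holomorphic function $\log\phi'$ has the boundary values $\log\theta'+i(\theta-\alpha+\frac\pi2)$. So $\theta-\alpha$ is the conjugate function of $\log\theta'$ in the variable $\theta$, up to a constant. Transform the conjugation integral to the variable $s$ and integrate by parts. With the Hilbert transform $\cH$ in $s$, this gives
\[
\alpha=\theta-\cH\log\theta'-\frac1\pi\int_\T\Psi(\cdot,s')\,(\log\theta')'(s')\,ds'+\text{const}.
\]
We use this formula to define $\alpha$ for all $v$ near $v_0$.

Let $\cG(v)\in H^2(\T)$ be the real function whose Fourier coefficients vanish for $|n|<n_0$ and equal the difference of the two sides of \eqref{eq:gain} for $n\ge n_0$. The map $\cG$ is analytic, it commutes with translations, and $\cG(v_0)=0$. It differs from $-\cH\log(1+v')$ by an analytic map into $H^{5/2}(\T)$. Therefore $D\cG(v_0)$ is a compact perturbation of $w\mapsto-\cH(w'/\theta')$, hence a Fredholm operator.

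For large $M$ its restriction to the modes $|n|>M$ has a bounded left inverse. By the analytic implicit function theorem, the high modes of a zero of $\cG$ near $v_0$ are an analytic function of its modes $|n|\le M$. The translates $v_0(\cdot+\tau)$ are zeros, and their low modes are analytic in $\tau$. Thus $\tau\mapsto v_0(\cdot+\tau)\in H^3(\T)$ is analytic near $0$. The same follows for the translates of $\alpha-s$ in $H^2(\T)$. Evaluating at a point shows that $\alpha$ is analytic.
\end{proof}

\subsection{Continuation to complex energies}

\begin{Lem}\label{lem:loop}
For every $A>0$ there is $\Delta_A>0$ such that $(T_-)$ holds for each persistent fraction with $\vartheta-p/q\le\min\{A/q,\Delta_A\}$.
\end{Lem}

\begin{proof}
Put $\eps_0=2\pi(\vartheta-p/q)/c_1$. Let $\eps$ move from $\eps_0$ to $2\eps_0$ along the real axis, then once around the circle $|\eps|=2\eps_0$ in the positive sense, and then back to $\eps_0$. Set
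\[
\de=c_1\eps(\eps-\eps_0).
\]
Apart from its endpoints this path avoids $\de=0$. Along it $|\de|\le2c_1|\eps|^2$, the argument of $\de$ grows from $0$ to $4\pi$, and that of $\sqrt\eps$ grows from $0$ to $\pi$. By \eqref{eq:om},
\[
\om-2\pi p/q=c_1(\eps_0-b^2)+\de b^{-2}+O\big(|b|^4\log\tfrac1{|b|}\big).
\]
As a function of $b^2$, the main part vanishes at $b^2=\eps$. Its derivative there is $-c_1(2-\eps_0/\eps)$, of modulus at least $c_1$. If $\eps_0$ is small, Rouch\'e's theorem gives a simple root $b_*^2=\eps(1+o(1))$. This root is holomorphic in $\de$ along the path, and $(b_*,\de)$ is admissible. Moreover $|\pa_\eta\om|\ge c_1$ at $\eta_*$, and $\pa_\eta^2\om=O(|b_*|^{-2})$. Finally $q|b_*|^2\le CA$.

Let $s$ be real and $|\eta-\eta_*|\le|b_*|^{9/4}$. By induction, \eqref{eq:map} gives for $j\le q$
\[
\eta^{(j)}=\eta+O(j|b_*|^5),\qquad s^{(j)}=s+j\om(\eta)+O(j|b_*|^3),
\]
with constants depending only on $\Om$ and $A$. In particular $\im s^{(j)}=O(|b_*|^{1/4})$, so for small $\eps_0$ all these iterates are defined. On the circle $|\eta-\eta_*|=|b_*|^{9/4}$, the term $q(\om(\eta)-\om(\eta_*))$ dominates the error $O(q|b_*|^3)$. Hence the equation $s^{(q)}=s+2\pi p$ has exactly one solution $\eta=\eta(s,\de)$ in this disc, and it is simple.

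Consequently $\eta^{(q)}-\eta$, evaluated at $\eta(s,\de)$, is holomorphic in $\de$ along the path. For small positive $\de$ at the start of the path it vanishes, by persistence and \eqref{eq:loc}. It therefore vanishes along the whole path. At the end of the path we are in the limit $(-)$, and \eqref{eq:map} gives $\eta(s,\de)=\eta_*+O(\de^2)$.
\end{proof}

For large $n$ and $n_2=\lfloor\vartheta n\rfloor$, equation \eqref{eq:first} now holds with both signs. Hence $\wh k_n=0$, so $k$ is a trigonometric polynomial, of degree $D$ say. Using \eqref{eq:first} with the sign $+$ once more, we get
\begin{equation}\label{eq:Wzero}
\wh W_{n_1,n_2}=0\quad\text{whenever } n_1+n_2>D \text{ and } \frac{n_2}{n_1+n_2}\text{ is persistent.}
\end{equation}

\subsection{The next order}

\begin{Lem}\label{lem:second}
The function $r$ is a trigonometric polynomial.
\end{Lem}

\begin{proof}
Let $n>2D$ be large and $n_2=\lfloor\vartheta n\rfloor-2D$. Both $(T_+)$ and $(T_-)$ hold for $n_2/n$. For $|j|\le D$ the fractions $n_2/(n-j)$ and $(n_2-j)/(n-j)$ are smaller than $\vartheta$ and close to it, hence persistent. By \eqref{eq:Wzero},
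\[
\wh W_{n_1-j,n_2}=\wh W_{n_1,n_2-j}=0\qquad\text{for }|j|\le D.
\]
The functions $k$, $k'$ and $k^2$ have no harmonic of order $n$. Lemma~\ref{lem:Y} and \eqref{eq:pick} therefore give $\wh P_n=\de^2\wh Y_n$ and, for every $\eta$,
\begin{equation}\label{eq:van}
\int_{-\pi}^\pi\wh Y^0_n\chi\,dx=\int_{-\pi}^\pi\wh Y^1_n\chi\,dx=0,\qquad
\wh Y^{\rm in}_n=-\frac{\eta^2(1+\nu)^2}{6\si_0}\,\wh r_n .
\end{equation}
By \eqref{eq:mel}, $\de^{-1}\int_\cC\wh Y_ne^{in\mu}dx\to0$ in both limits. We compute this limit in terms of
\[
I_1=\int\Big(\frac{1-\nu^2}{\si_0}-\frac1\bs\Big)d\xi,\qquad
I_2=\int\Big(\frac{1+\nu}{\si_0}-\frac1\bs\Big)d\xi .
\]

First consider $\wh Y_n-\wh Y_n^0$. In the chart $(x,t)$ we have $\wh Y_n^0=\wh Y_n|_{t=0}$, and $\wh Y_n|_{x=0}=\wh Y^{\rm in}_n$ is even in $t$. Thus $\pa_t\wh Y_n$ vanishes at $x=t=0$, and
\[
\wh Y_n-\wh Y^0_n=O(t^2+|xt|)=O(\xi^{-2}+\de)\qquad\text{for }|\xi|\ge10 .
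\]
Split the integral at $|x|=\sqrt\de$. Apply dominated convergence in $x$ to the outer part and in $\xi$ to the inner part. With \eqref{eq:van} and $(1+\nu)^2=2(1+\nu)-(1-\nu^2)$ we obtain
\begin{align*}
\frac1\de\int_\cC(\wh Y_n-\wh Y^0_n)e^{in\mu}dx
&\to\int_{-\pi}^\pi\wh Y^1_n\chi\,dx+\int\big(\wh Y^{\rm in}_n(\xi)-\wh Y^{\rm in}_n(\infty)\big)d\xi\\
&=-\frac{\eta^2}6(2I_2-I_1)\,\wh r_n .
\end{align*}

Next consider $\wh Y_n^0$. At $\eta=\eta_*$ we have $\mu(\pi)=\pi(n_2/n-\frac12)$. So $e^{in\mu}=\chi e^{in\tilde\mu}$, where $\tilde\mu(x)=\mu(x)-\frac x\pi\mu(\pi)$. The definition of $\mu$ shows that $\tilde\mu/\de$ is bounded and tends to $-\frac\eta4I_1(\sgn x-x/\pi)$ for fixed $x\ne0$. In the limit $(-)$ the function $\wh Y^0_n\chi$ is holomorphic near $0$, so in both limits its integral over $\cC$ vanishes by \eqref{eq:van}. Hence
\[
\frac1\de\int_\cC\wh Y^0_ne^{in\mu}dx\to-\frac{in\eta}4I_1\int_{-\pi}^\pi\wh Y^0_n\,\chi\,\Big(\sgn x-\frac x\pi\Big)dx .
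\]

The last integral and the limit of $\eta_*$ are the same for $(+)$ and $(-)$. Adding the two contributions, we find a single number $X$ with
\begin{equation}\label{eq:sys}
I_1^+X=I_2^+\,\wh r_n,\qquad I_1^-X=I_2^-\,\wh r_n .
\end{equation}

It remains to show that this system is nonsingular for large $n$, that is, for small $|b|$. By \eqref{eq:I1}, $I_1^\pm=-2b^{-2}+O(\log\frac1{|b|})$. In $I_2^-$ the turns around $|\xi|=10$ contribute nothing, because the integrand is even and single-valued there. So the parts of $I_2^+$ and $I_2^-$ with $|\xi|\ge\frac1{10}$ agree. On $|\xi|\le\frac1{10}$ the integrand is $(\xi^2+b^2)^{-1/2}$ plus a bounded term. As $b\to0$ this term tends to a function holomorphic in the disc, whose integral does not depend on the path. The first term has integral $2\log\frac1{5b}+o(1)$. Therefore
\[
I_2^\pm=-2\log b+C+o(1),
\]
with the same constant $C$, where $\im\log b$ is $0$ and $\pi$, respectively. It follows that
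\[
I_1^+I_2^--I_1^-I_2^+=4\pi i\,b^{-2}(1+o(1))\ne0 .
\]
By \eqref{eq:sys}, $\wh r_n=0$ for all large $n$.
\end{proof}

By Lemma~\ref{lem:exp}(a), $S_\phi(\ga)\ga'^2=r-ik'$ is a trigonometric polynomial as well. Proposition~\ref{prop:rigid} now follows from Proposition~\ref{prop:disc}.

\section{Proof of Proposition~\ref{prop:disc}}\label{sec:disc}

\begin{proof}
Since $k$ is a trigonometric polynomial with mean value $1$, we can write $\ga(s)=f(e^{is})$, where $f$ is holomorphic in $\C\setminus\{0\}$ and $f'=e^T$. Here $T$ is a Laurent polynomial which is purely imaginary on the unit circle. By assumption there is a Laurent polynomial $B$ with
\[
S_\phi(f(\zeta))f'(\zeta)^2=B(\zeta)
\]
near that circle. If $B\equiv0$, then $\phi$ is a M\"obius map and $\Om$ is a disc. So let $B\not\equiv0$.

Glue $\Om$ to $\{|\zeta|>1-\eps\}\cup\{\infty\}$ by means of $f$, with $\eps>0$ small. The result is a compact simply connected Riemann surface. Let $u$ be a global coordinate on it with $u=\infty$ at $\zeta=\infty$. Then $u(\zeta)=u_1\zeta+O(1)$ at infinity, with $u_1\ne0$.

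The identity on $\Om$ and the map $f$ together define an entire function $Z(u)$ without critical points. Likewise, $S_\phi(z)dz^2$ and $B(\zeta)d\zeta^2$ define a quadratic differential $A(u)du^2$ with $A$ entire. Write $Z'=e^U$. For $|\zeta|>1$ we have
\begin{equation}\label{eq:glue}
e^{U(u)}u'=e^{T(\zeta)},\qquad A(u)u'^2=B(\zeta).
\end{equation}
Thus $U$ and $A$ have polynomial growth, so they are polynomials. Take the logarithmic derivative of $Ae^{-2U}=Be^{-2T}$, square it, and divide by the second equation in \eqref{eq:glue}. This gives
\begin{equation}\label{eq:alg}
\frac{(A'/A-2U')^2}{A}(u)=\frac{(B'/B-2T')^2}{B}(\zeta).
\end{equation}
We claim that $u'$ is constant.

Suppose first that both sides of \eqref{eq:alg} are constant. A zero of $A$ in $\C$, or of $B$ in $\C\setminus\{0\}$, would produce a pole. So $A$ is constant and $B$ is a monomial. Then $u'^2$ is a monomial with the limit $u_1^2\ne0$ at infinity, hence constant.

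Otherwise \eqref{eq:alg} shows that $u$ is an algebraic function of $\zeta$. Then both $T-U(u)$ and its exponential $u'$ are algebraic. A nonconstant algebraic function has a pole on its Riemann surface, where its exponential has an essential singularity. So $T-U(u)$ is constant, and so is $u'$.

In both cases $u$ is an affine function of $\zeta$. By \eqref{eq:glue}, $T$ is then a polynomial in $\zeta$. Being purely imaginary on the unit circle, it is constant. Therefore $\ga'(s)$ is a constant multiple of $e^{is}$, and $\Ga$ is a circle.
\end{proof}

\end{document}
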